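\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thmint}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pg}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\vol}{vol}

\title[Degrees of compositions of rational maps]{Horn's inequalities and sharp growth bounds for degrees of compositions of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to multiplicative constants, all universal relations between the degrees of two dominant rational maps and those of their composition, in any dimension $n$ and any characteristic. After an explicit normalization, the ratios of consecutive degrees are exactly the singular values of two real matrices and of their product. The submultiplicativity theorem of Dinh--Sibony, Truong and Dang is thus one family among Horn's inequalities, all of which hold. We find the optimal constant when the index sets are intervals. We use this case to show that the largest first degree of a composition of $p$ maps from a bounded family is exponential in $p$ up to a factor $O(p^{2n-2})$. This exponent is optimal.
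\end{abstract}

\maketitle

\section*{Introduction}

Let $f:X\dashrightarrow Y$ be a dominant rational map between normal projective varieties of dimension $n\geqslant 2$ over an algebraically closed field $\kk$ of any characteristic. We suppose that $X$ and $Y$ are \emph{polarized}, that is, equipped with big and nef Cartier divisors $H_X$ and $H_Y$. With $\pi_1,\pi_2$ the two projections of the normalized graph of $f$, the degrees of $f$ and their successive ratios are
\[
\deg_i(f)=(\pi_1^*H_X^{n-i}\cdot\pi_2^*H_Y^{i})\quad(0\leqslant i\leqslant n),
\qquad
\rho_i(f)=\frac{\deg_i(f)}{\deg_{i-1}(f)}\quad(1\leqslant i\leqslant n).
\]
We put $s_i(f)=2^{n+1-2i}\rho_i(f)$. For a real matrix $F$, we write $s_1(F)\geqslant\dots\geqslant s_n(F)$ for its singular values. The singular values of $F$, $G$ and $FG$ are related by Horn's inequalities. These are indexed by the \emph{Horn triples} $(I,J,K)$ of subsets of $\{1,\dots,n\}$, whose definition is recalled in \S\ref{sec_horn}. We show that they also govern rational maps.

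\begin{thmint}\label{thm_A}
\begin{enumerate}
\item[(i)] Let $g:X\dashrightarrow Y$ and $f:Y\dashrightarrow Z$ be dominant rational maps between polarized varieties of dimension $n$. There exist $F,G\in\GL_n(\R)$ such that, for all $i$,
\[
s_i(f)=s_i(F),\qquad s_i(g)=s_i(G),\qquad s_i(f\circ g)=s_i(FG).
\]
In particular, for every Horn triple $(I,J,K)$ of subsets of cardinality $r$,
\begin{equation}\label{eq_horn}
\prod_{k\in K}\rho_k(f\circ g)\leqslant 2^{r(n-r)}\prod_{i\in I}\rho_i(f)\prod_{j\in J}\rho_j(g).
\end{equation}
\item[(ii)] Conversely, there is a constant $C>0$ depending only on $n$ with the following property. If $F,G\in\GL_n(\R)$ satisfy $|\det F|\geqslant 1$ and $|\det G|\geqslant 1$, then there are dominant rational self-maps $f,g$ of $(\Pg^n,\mathcal O(1))$ such that, for all $i$,
\[
\frac{s_i(f)}{s_i(F)},\quad \frac{s_i(g)}{s_i(G)},\quad \frac{s_i(f\circ g)}{s_i(FG)}\ \in\ [C^{-1},C].
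\]
If $|\det F|=|\det G|=1$, then $f$ and $g$ can be chosen birational.
\end{enumerate}
\end{thmint}

For $I=J=K=\{1,\dots,r\}$, inequality \eqref{eq_horn} takes the form
\begin{equation}\label{eq_submult}
\deg_r(f\circ g)\leqslant C\deg_r(f)\deg_r(g).
\end{equation}
Applied to the identity map between two polarizations, it also shows that a change of polarization affects the degrees by a bounded factor. These are the two assertions of Dang's main theorem \cite[Theorem 1]{Dan20}.

The other Horn triples give new restrictions. For instance, let $f,g$ be birational maps of $\Pg^3$ with bidegrees $(\deg_1,\deg_2)$ equal to $(t,t^2)$ and $(t^2,t)$. Log-concavity and submultiplicativity, applied to $f$, $g$, $f\circ g$ and their inverses, allow $f\circ g$ to have bidegree $(t,t^2)$. The inequality $\rho_2(f\circ g)\leqslant4\rho_1(f)\rho_2(g)$ excludes this when $t>4$. Assertion (ii) says that the list of restrictions is now complete (see Remark \ref{rem_complete}).

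\medskip

Over the complex numbers, \eqref{eq_submult} is due to Dinh and Sibony \cite{DS05}. In arbitrary characteristic it was obtained by Truong \cite{Tru20} and by Dang, whose constant is $(n-r+1)^r/(H_Y^n)$. The reverse Khovanskii--Teissier inequality of Jiang and Li \cite{JL23} lowers this to $\binom nr/(H_Y^n)$. We obtain the optimal constant for all Horn triples made of intervals. The constant of Jiang and Li is the case $a=b=0$ below, and $r=1$ gives the analogues of Weyl's inequalities.

\begin{thmint}\label{thm_B}
Let $f,g$ be as in Theorem \ref{thm_A}.(i), and let $a,b\geqslant0$ and $r\geqslant1$ be integers with $a+b+r\leqslant n$. Then
\[
\frac{\deg_{a+b+r}(f\circ g)}{\deg_{a+b}(f\circ g)}\leqslant
\binom{a+r}{r}\binom{b+r}{r}\binom{n-a-b}{r}\,
\frac{\deg_{b+r}(f)}{\deg_{b}(f)}\,\frac{\deg_{a+r}(g)}{\deg_{a}(g)}.
\]
For each $(n,a,b,r)$, no smaller constant is valid for all polarized varieties $X,Y,Z$, even if they are toric and $f,g$ are birational.
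\end{thmint}

The numbers $\binom ni\deg_i/\deg_0$ are exactly submultiplicative, so one might hope that their successive ratios could replace the $s_i$ in Theorem \ref{thm_A}.(i). This is false. For $n=3$ it would give $\rho_2(f\circ g)\leqslant3\rho_1(f)\rho_2(g)$, whereas the best constant is $4$ by Theorem \ref{thm_B}.

\medskip

The idea behind both theorems is visible on a surface. Let $A,B,C$ be the pullbacks of $H_X,H_Y,H_Z$ to a common model. The Hodge index theorem gives $(B^2)(A\cdot C)\leqslant2(A\cdot B)(B\cdot C)$, together with the two inequalities obtained by permuting the classes. In dimension $n$, the numbers $(A^x\cdot B^y\cdot C^z)$ fill a triangle whose sides carry the degrees of $g$, $f$ and $f\circ g$, and the same inequality holds on each small rhombus. After a quadratic correction, their logarithms form a \emph{hive} in the sense of Knutson and Tao \cite{KT99}.

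The link between hives and coefficients of ternary forms is not ours. It was found by Speyer \cite{Spe05} and Br\"and\'en \cite{Bra10} for stable polynomials, and it extends to the Lorentzian polynomials of Br\"and\'en and Huh \cite{BH20}. The bounded coefficient ratios of ternary Lorentzian polynomials were recently described in \cite{BRS26,CGLWW26}. Theorem \ref{thm_A}.(i) carries this link over to rational maps. Theorem \ref{thm_B} uses the inequality of Jiang and Li in place of the Hodge index theorem.

\medskip

We then turn to compositions of many maps. Let $S$ be a non-empty set of dominant rational self-maps of a polarized variety $X$. We call $S$ \emph{bounded} if $\deg_1$ is bounded on $S$, as happens for any finite set. We put
\[
\deg_i(S^p)=\sup_{f_1,\dots,f_p\in S}\deg_i(f_p\circ\dots\circ f_1),\qquad
\lambda_i(S)=\lim_{p\to+\infty}\deg_i(S^p)^{1/p}.
\]
Inequality \eqref{eq_submult} shows that the limit exists, but it gives no rate for the subexponential sequence $\deg_i(S^p)/\lambda_i(S)^p$.

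\begin{thmint}\label{thm_C}
Let $S$ be a bounded set of dominant rational self-maps of a polarized variety of dimension $n$, and let $i\in\{1,n-1\}$. There is a constant $C>0$ such that, for all $p\geqslant1$,
\[
C^{-1}\lambda_i(S)^p\leqslant\deg_i(S^p)\leqslant C\,p^{2n-2}\,\lambda_i(S)^p .
\]
\end{thmint}

When $S$ consists of one map, this is a recent theorem of Hu \cite[Theorem 1.1]{Hu26}, who treats every codimension $i$, with exponent $2i(n-i)$. The exponent is already optimal for isogenies of powers of an elliptic curve \cite[Theorem A.1]{HJ26}. Hu applies a maximum principle to the second differences of $p\mapsto\log\deg_i(f^p)$, which relies on iterating a single map. From \cite{HJ26,Hu26} we borrow the use of Ptolemy's inequality. We combine it with Theorem \ref{thm_B} and with nef classes that play the role of the norms of Rota and Strang \cite{RS60}.

Two questions remain open here: the best constant in \eqref{eq_horn} for an arbitrary Horn triple, and the analogue of Theorem \ref{thm_C} for $2\leqslant i\leqslant n-2$. Both arise only for $n\geqslant4$ (see Remark \ref{rem_dual}).

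\subsection*{Organization of the paper}
Section \ref{sec_classes} sets up the numerical classes and the known inequalities that we need. Theorem \ref{thm_A} is proved in \S\ref{sec_horn}, Theorem \ref{thm_B} in \S\ref{sec_constants}, and Theorem \ref{thm_C} in \S\ref{sec_dyn}.

\section{Numerical classes}\label{sec_classes}

\subsection{General facts}\label{subsec_general}

Fix a polarized variety $X$, its function field $\cK$, and an algebraic closure $\overline\cK$. A \emph{model} is a normal projective variety $Y$ of dimension $n$ together with a $\kk$-embedding $\kk(Y)\to\overline\cK$. A model $Y'$ \emph{dominates} $Y$ if there is a morphism $Y'\to Y$ compatible with the embeddings. Any finite set of models is dominated by a single one.

We identify a real numerical class of Cartier divisors on a model with its pullbacks to the dominating models, and we denote by $\cN$ the convex cone of all big and nef classes. Given $L_1,\dots,L_n\in\cN$, choose a model $Y$ dominating $X$ on which they are all defined, and set
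\[
(L_1\cdots L_n)=\frac{(L_1\cdots L_n)_Y}{[\kk(Y):\cK]}>0 .
\]
By the projection formula this does not depend on $Y$. We write $L\leqslant L'$ if $(L\cdot\Omega)\leqslant(L'\cdot\Omega)$ for every product $\Omega$ of $n-1$ classes of $\cN$. For $A,B\in\cN$ we put
\[
\rho_i(A,B)=\frac{(A^{n-i}\cdot B^i)}{(A^{n-i+1}\cdot B^{i-1})}\qquad(1\leqslant i\leqslant n).
\]

Let $g:X\dashrightarrow Y$ and $f:Y\dashrightarrow Z$ be dominant. The embeddings $g^*$ and $g^*f^*$ turn $Y$ and $Z$ into models. If $A,B,C\in\cN$ are the classes of $H_X,H_Y,H_Z$, then
\begin{equation}\label{eq_dictionary}
\rho_i(g)=\rho_i(A,B),\qquad\rho_i(f)=\rho_i(B,C),\qquad\rho_i(f\circ g)=\rho_i(A,C).
\end{equation}

\subsection{Positivity}

All the results recalled here hold in any characteristic. Siu's inequality (see \cite[\S3.4]{Dan20}) gives, for $A,B\in\cN$,
\begin{equation}\label{eq_siu}
B\leqslant n\frac{(B\cdot A^{n-1})}{(A^n)}\,A .
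\end{equation}
In particular, any class of $\cN$ is bounded by a multiple of any other.

If $\Omega$ is a product of $n-2$ classes of $\cN$, the Hodge index theorem says that the form $(L,L')\mapsto(L\cdot L'\cdot\Omega)$ has at most one positive eigenvalue (see \cite[Proposition 2.2]{Hu26}). It yields the Khovanskii--Teissier inequalities $\rho_1(A,B)\geqslant\dots\geqslant\rho_n(A,B)$.

\begin{thm}[Jiang--Li]\label{thm_JL}
Let $A,B,C\in\cN$, let $k,l\geqslant0$ with $k+l\leqslant n$, and let $\Omega$ be a product of $n-k-l$ classes of $\cN$. Then
\[
(A^{k+l}\cdot\Omega)\,(B^k\cdot C^l\cdot\Omega)\leqslant\binom{k+l}{k}(A^l\cdot B^k\cdot\Omega)\,(A^k\cdot C^l\cdot\Omega).
\]
\end{thm}

\begin{proof}
For three nef divisors on a projective variety of dimension $k+l$, without $\Omega$, this is \cite[Theorem 1.1]{JL23}. In general we may suppose $k,l\geqslant1$, the other cases being equalities. By continuity we may also suppose that all classes are rational and ample on one model. By Bertini's theorem, $\Omega$ is then a positive multiple of the class of an irreducible subvariety of dimension $k+l$, and we restrict to it.
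\end{proof}

We call $A$ the \emph{center} of this inequality. The next statement is Ptolemy's inequality, with the proof given in \cite[Lemma 2.3]{Hu26}.

\begin{lem}\label{lem_ptolemy}
Let $\Omega$ be a product of $n-2$ classes of $\cN$, and write $[L,L']=(L\cdot L'\cdot\Omega)$. For $A,B,L,L'\in\cN$, one has
\[
\left|\sqrt{\frac{[B,L]}{[A,L]}}-\sqrt{\frac{[B,L']}{[A,L']}}\right|\leqslant\sqrt{\frac{[A,B]\,[L,L']}{[A,L]\,[A,L']}} .
\]
\end{lem}

\begin{proof}
Replace by zero the diagonal of the Gram matrix of the four classes. The new matrix still has at most one positive eigenvalue, and its trace vanishes, so its determinant is non-positive. This determinant equals
\[
-(x+y+z)(-x+y+z)(x-y+z)(x+y-z),
\]
where $x,y,z$ are the positive square roots of $[B,L][A,L']$, $[B,L'][A,L]$ and $[A,B][L,L']$. Hence $|x-y|\leqslant z$. Divide by $\sqrt{[A,L][A,L']}$.
\end{proof}

\section{Horn's inequalities}\label{sec_horn}

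\subsection{Hives and singular values}

To a subset $I=\{i_1<\dots<i_r\}$ of $\{1,\dots,n\}$ one associates the partition $\tau(I)=(i_r-r,\dots,i_1-1)$. Three subsets $I,J,K$ of the same cardinality $r$, with $1\leqslant r<n$, form a \emph{Horn triple} if the Littlewood--Richardson coefficient $c^{\tau(K)}_{\tau(I)\tau(J)}$ is non-zero. This implies
\begin{equation}\label{eq_sum}
\sum_{i\in I}i+\sum_{j\in J}j-\sum_{k\in K}k=\frac{r(r+1)}2 .
\end{equation}

\begin{defi}
Let $T_m=\{(x,y,z)\in\Z_{\geqslant0}^3: x+y+z=m\}$, and let $e_1,e_2,e_3$ be the standard basis of $\Z^3$. A \emph{hive} is a function $h:T_n\to\R$ such that
\[
h(u+2e_i)+h(u+e_j+e_k)\leqslant h(u+e_i+e_j)+h(u+e_i+e_k)
\]
whenever $u\in T_{n-2}$ and $\{i,j,k\}=\{1,2,3\}$. Its \emph{boundary} is the triple $(\alpha,\beta,\gamma)$ of vectors of $\R^n$ given by
\begin{align*}
\alpha_i&=h(n-i,i,0)-h(n-i+1,i-1,0),\\
\beta_i&=h(0,n-i,i)-h(0,n-i+1,i-1),\\
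\gamma_i&=h(n-i,0,i)-h(n-i+1,0,i-1).
\end{align*}
\end{defi}

We use the solution of Horn's problem in the following form.

\begin{thm}\label{thm_KT}
For non-increasing vectors $\alpha,\beta,\gamma\in\R^n$, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] The triple $(\alpha,\beta,\gamma)$ is the boundary of a hive.
\item[(b)] One has $\sum_k\gamma_k=\sum_i\alpha_i+\sum_j\beta_j$, and $\sum_{k\in K}\gamma_k\leqslant\sum_{i\in I}\alpha_i+\sum_{j\in J}\beta_j$ for every Horn triple.
\item[(c)] There exist $F,G\in\GL_n(\R)$ with $s_i(F)=e^{\alpha_i}$, $s_i(G)=e^{\beta_i}$ and $s_i(FG)=e^{\gamma_i}$ for all $i$.
\end{enumerate}
\end{thm}

By the work of Klyachko and of Knutson and Tao, each of (a) and (b) characterizes the spectra of two Hermitian, or real symmetric, matrices and of their sum; see \cite{KT99} and the survey \cite{Ful00}. The passage to singular values of products is due to Klyachko \cite{Kly00} for complex matrices, and to Alekseev, Meinrenken and Woodward \cite{AMW01} for real ones. Transposition shows that these conditions are symmetric in $\alpha$ and $\beta$.

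\subsection{Proof of Theorem \ref{thm_A}.(i)}

Let $A,B,C$ be as in \eqref{eq_dictionary}. For $(x,y,z)\in T_n$, put
\[
v(x,y,z)=(A^x\cdot B^y\cdot C^z),\qquad q(x,y,z)=\tfrac12(x^2+y^2+z^2),\qquad h=\log v-q\log2 .
\]
The case $k=l=1$ of Theorem \ref{thm_JL} gives, for $u\in T_{n-2}$ and $\{i,j,k\}=\{1,2,3\}$,
\[
v(u+2e_i)\,v(u+e_j+e_k)\leqslant2\,v(u+e_i+e_j)\,v(u+e_i+e_k).
\]
On the other hand,
\[
q(u+2e_i)+q(u+e_j+e_k)-q(u+e_i+e_j)-q(u+e_i+e_k)=1 .
\]
Hence $h$ is a hive.

We have $q(n-i,i,0)-q(n-i+1,i-1,0)=-(n+1-2i)$, and likewise on the other two sides. By \eqref{eq_dictionary}, the boundary of $h$ is therefore
\[
\alpha_i=\log s_i(g),\qquad\beta_i=\log s_i(f),\qquad\gamma_i=\log s_i(f\circ g).
\]
These vectors are non-increasing. Theorem \ref{thm_KT}, with $\alpha$ and $\beta$ exchanged, provides $F$ and $G$, as well as the inequalities $\prod_Ks_k(f\circ g)\leqslant\prod_Is_i(f)\prod_Js_j(g)$. When these are written in terms of the $\rho_i$, identity \eqref{eq_sum} shows that the exponent of $2$ on the right is $r(n+1)-r(r+1)=r(n-r)$. This is \eqref{eq_horn}.\qed

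\subsection{Monomial maps}

Denote by $\MV$ the mixed volume in $\R^n$, normalized by $\MV(P,\dots,P)=n!\vol(P)$, and write $P[i]$ for $i$ copies of $P$. Full-dimensional lattice polytopes define big and nef divisors on a common projective toric variety, and their intersection numbers are the mixed volumes \cite[\S5.4]{Ful93}.

A non-singular integer matrix $M$ defines a dominant self-map $\phi_M$ of $\Pg^n$, whose $k$-th affine coordinate is $\prod_lx_l^{M_{kl}}$. One has $\phi_M\circ\phi_N=\phi_{MN}$. The following estimate underlies the computation of the dynamical degrees of these maps in \cite{FW12,Lin12}.

\begin{lem}\label{lem_monomial}
The ratios $s_i(\phi_M)/s_i(M)$ lie between two positive constants depending only on $n$.
\end{lem}

\begin{proof}
We have $\deg_i(\phi_M)=\MV(\Delta[n-i],M^{\mathsf T}\Delta[i])$, where $\Delta$ is the standard simplex. Mixed volumes are monotone and translation invariant. So, up to factors depending only on $n$, we may replace $\Delta$ by the unit ball, then $M^{\mathsf T}$ by the diagonal matrix of its singular values, and finally the ball by the unit cube. The result is $i!(n-i)!$ times the $i$-th elementary symmetric function of the $s_j(M)$. Thus $\deg_i(\phi_M)$ is comparable to $s_1(M)\cdots s_i(M)$.
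\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}.(ii)]
Multiplying $F$ on the left and $G$ on the right by orthogonal matrices, we may write $F=aF_0$ and $G=bG_0$, with $a,b\geqslant1$ and $F_0,G_0\in\SL_n(\R)$.

The space $\SL_n(\Z)\backslash\SL_n(\R)$ carries a probability measure invariant under right translations. Fix once and for all a compact set $Q\subset\SL_n(\R)$ whose image has measure greater than $2/3$. Any three right translates of this image have a common point. Hence there exist $x\in\SL_n(\R)$, $m_0,m_1,m_2\in\SL_n(\Z)$ and $q_0,q_1,q_2\in Q$ such that
\[
x=m_0q_0,\qquad xF_0=m_1q_1,\qquad xF_0G_0=m_2q_2 .
\]
The matrices $M=m_0^{-1}m_1$ and $N=m_1^{-1}m_2$ belong to $\SL_n(\Z)$ and satisfy
\[
M=q_0F_0q_1^{-1},\qquad N=q_1G_0q_2^{-1},\qquad MN=q_0F_0G_0q_2^{-1}.
\]
Their singular values are therefore those of $F_0$, $G_0$ and $F_0G_0$, up to factors controlled by $Q$. Since $a/2\leqslant\lfloor a\rfloor\leqslant a$, and similarly for $b$, Lemma \ref{lem_monomial} shows that $f=\phi_{\lfloor a\rfloor M}$ and $g=\phi_{\lfloor b\rfloor N}$ have the required property. They are birational when $a=b=1$.
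\end{proof}

\begin{rem}\label{rem_complete}
For a self-map, $\prod_is_i(f)$ is the topological degree, which is at least $1$. By Theorem \ref{thm_A}, the set of triples $(\log s(f),\log s(g),\log s(f\circ g))$ arising on $\Pg^n$ is thus at finite Hausdorff distance from a polyhedral cone. This cone is defined by condition (b), the monotonicity of $\alpha,\beta,\gamma$, and the inequalities $\sum\alpha_i\geqslant0$ and $\sum\beta_j\geqslant0$. By Farkas' lemma, every monomial inequality between the degrees of $f$, $g$ and $f\circ g$ which holds on $\Pg^n$ up to a constant is a consequence of these conditions.
\end{rem}

\section{Optimal constants}\label{sec_constants}

In this section we prove Theorem \ref{thm_B}. We set $c=n-a-b-r$, and for $A,B\in\cN$ we write $\rho_{a,r}(A,B)=\rho_{a+1}(A,B)\cdots\rho_{a+r}(A,B)$.

\subsection{The inequality}

By \eqref{eq_dictionary}, the inequality of Theorem \ref{thm_B} follows from the next statement.

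\begin{prop}\label{prop_weyl}
For all $A,B,C\in\cN$, one has
\[
\rho_{a+b,r}(A,C)\leqslant\binom{a+r}{r}\binom{b+r}{r}\binom{c+r}{r}\,\rho_{a,r}(A,B)\,\rho_{b,r}(B,C).
\]
\end{prop}

\begin{proof}
Put $v(x,y,z)=(A^x\cdot B^y\cdot C^z)$. We apply Theorem \ref{thm_JL} three times: with center $A$ and $\Omega=A^cB^a$, with center $B$ and $\Omega=B^aC^b$, and with center $C$ and $\Omega=A^cC^b$. This gives
\begin{align*}
v(b+c+r,a,0)\,v(c,a+r,b)&\leqslant\tbinom{b+r}{r}\,v(b+c,a+r,0)\,v(c+r,a,b),\\
v(0,a+c+r,b)\,v(c,a,b+r)&\leqslant\tbinom{c+r}{r}\,v(0,a+c,b+r)\,v(c,a+r,b),\\
v(c,0,a+b+r)\,v(c+r,a,b)&\leqslant\tbinom{a+r}{r}\,v(c+r,0,a+b)\,v(c,a,b+r).
\end{align*}
In the product of these inequalities, the factors $v(c+r,a,b)$, $v(c,a+r,b)$ and $v(c,a,b+r)$ cancel. What remains is the claim.
\end{proof}

\subsection{Toric examples}

For a convex body $P\subset\R^n$ and a set $E$ of coordinates, let $P\langle E\rangle$ be $|E|!$ times the volume of the projection of $P$ to $\R^E$, with $P\langle\emptyset\rangle=1$. For $e\in\R^n$, let $t^eP$ be the image of $P$ under the diagonal matrix with entries $t^{e_k}$, and put $e(E)=\sum_{k\in E}e_k$.

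\begin{lem}\label{lem_limit}
Let $P,P'$ be full-dimensional convex bodies and let $|E|=i$. Suppose that $e'_k-e_k>e'_l-e_l$ for all $k\in E$ and $l\notin E$. Then, as $t\to+\infty$,
\[
\MV(t^eP[n-i],t^{e'}P'[i])\sim t^{e(E^c)+e'(E)}\,P\langle E^c\rangle\,P'\langle E\rangle .
\]
\end{lem}

\begin{proof}
Choose $\theta$ with $e'_k-e_k>\theta>e'_l-e_l$ for $k\in E$ and $l\notin E$. Scale the second body by $t^{-\theta}$. Then apply to both bodies the diagonal matrix with entries $t^{\theta-e'_k}$ for $k\in E$ and $t^{-e_l}$ for $l\notin E$. These operations multiply the mixed volume by $t^{-e(E^c)-e'(E)}$. The resulting bodies converge to the projections of $P$ to $\R^{E^c}$ and of $P'$ to $\R^E$, whose mixed volume is $P\langle E^c\rangle P'\langle E\rangle$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_B}]
Split the coordinates into blocks $R,U,V,W$ of sizes $r,a,b,c$. We denote unions of blocks by juxtaposition. For an ordering $(T,T',T'')$ of $(U,V,W)$, consider the lattice polytope
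\[
\Pi(T,T')=\{x\in\R_{\geqslant0}^n:\ x(T)+x(T')\leqslant1,\ \ x(T)+x(R)\leqslant1,\ \ x(T'')\leqslant1\}.
\]
Its projections to $\R^T$, $\R^{TT'}$ and $\R^{TR}$ are standard simplices. Its projection to $\R^{TT'R}$ is an iterated pyramid of height one over a product of two standard simplices; such bodies are extremal for the local Loomis--Whitney inequality of \cite{AAGJV19}. For $\Pi=\Pi(T,T')$ we thus have
\[
\Pi\langle T\rangle=\Pi\langle TT'\rangle=\Pi\langle TR\rangle=1,\qquad\Pi\langle TT'R\rangle=\binom{|T'|+r}{r}.
\]

Put $P_1=\Pi(W,V)$, $P_2=\Pi(U,W)$ and $P_3=\Pi(V,U)$. Let $e^1,e^2,e^3\in\Z^n$ be constant on each block, with the following values on $(R,U,V,W)$:
\[
e^1=(1,0,1,2),\qquad e^2=(1,2,0,1),\qquad e^3=(1,1,2,0).
\]
For an integer $t\geqslant1$, let $X,Y,Z$ be the polarized toric varieties of $t^{e^1}P_1$, $t^{e^2}P_2$, $t^{e^3}P_3$. Let $g$ and $f$ be the birational maps induced by the identity of the torus, and let $A,B,C$ be as in \eqref{eq_dictionary}. The differences of exponents are
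\[
e^2-e^1=(0,2,-1,-1),\qquad e^3-e^2=(0,-1,2,-1),\qquad e^3-e^1=(0,1,1,-2).
\]
Lemma \ref{lem_limit} therefore applies to $(A,B)$ with $E=U$ or $UR$, to $(B,C)$ with $E=V$ or $VR$, and to $(A,C)$ with $E=UV$ or $UVR$. The three exponents agree on $R$, so the powers of $t$ cancel in each ratio. As $t\to+\infty$ we get
\begin{align*}
\rho_{a,r}(A,B)&\longrightarrow\frac{P_1\langle VW\rangle P_2\langle UR\rangle}{P_1\langle VWR\rangle P_2\langle U\rangle}=\binom{b+r}{r}^{-1},\\
\rho_{b,r}(B,C)&\longrightarrow\frac{P_2\langle UW\rangle P_3\langle VR\rangle}{P_2\langle UWR\rangle P_3\langle V\rangle}=\binom{c+r}{r}^{-1},\\
\rho_{a+b,r}(A,C)&\longrightarrow\frac{P_1\langle W\rangle P_3\langle UVR\rangle}{P_1\langle WR\rangle P_3\langle UV\rangle}=\binom{a+r}{r}.
\end{align*}
So the inequality of Theorem \ref{thm_B} becomes an equality in the limit.
\end{proof}

\begin{rem}\label{rem_dual}
The Horn triples with $r=1$ are the $(\{i\},\{j\},\{i+j-1\})$, and their best constant is $ij(n+2-i-j)$. The triples with $r=n-1$ are obtained from these by taking complements and applying $k\mapsto n+1-k$. Since $\rho_k(B,A)=\rho_{n+1-k}(A,B)^{-1}$, the corresponding inequalities are those with $r=1$ for the classes $(C,B,A)$. The examples above are birational and can be reversed, so the best constants are the same. In particular, Theorem \ref{thm_B} gives the best constant for every Horn triple when $n\leqslant3$.
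\end{rem}

\section{Application to dynamics}\label{sec_dyn}

In this section we prove Theorem \ref{thm_C}. We write $H=H_X$.

\subsection{Similitudes}

A \emph{similitude} is an additive and homogeneous bijection of $\cN$ which multiplies all intersection numbers by one positive constant. It preserves the relation $\leqslant$ and the ratios $\rho_i$.

Let $f$ be a dominant rational self-map of $X$, and put $\delta(f)=[\cK:f^*\cK]$. Choose an extension of $f^*:\cK\to\cK$ to an automorphism $\tilde f$ of $\overline\cK$. Composing the embedding of each model with $\tilde f$ defines a similitude, still denoted $\tilde f$, which multiplies intersection numbers by $\delta(f)$. If $\varphi=f_p\circ\dots\circ f_1$, then $\tilde f_1\cdots\tilde f_p$ extends $\varphi^*$. Hence
\begin{equation}\label{eq_words}
\begin{aligned}
\deg_1(\varphi)&=(\tilde f_1\cdots\tilde f_pH\cdot H^{n-1}),\\
\deg_{n-1}(\varphi)&=\delta(f_1)\cdots\delta(f_p)\,(\tilde f_p^{-1}\cdots\tilde f_1^{-1}H\cdot H^{n-1}).
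\end{aligned}
\end{equation}
Both cases of Theorem \ref{thm_C} will therefore follow from one statement. A \emph{word} in a set $\Sigma$ of similitudes is a finite sequence $w=\sigma_1\cdots\sigma_p$ of elements of $\Sigma$, acting on $\cN$ by composition. Its length is $|w|=p$, and the empty word is allowed.

\begin{thm}\label{thm_similitudes}
Let $\Sigma$ be a non-empty set of similitudes, and suppose that for some $\kappa\geqslant1$ one has $\kappa^{-1}H\leqslant\sigma H\leqslant\kappa H$ for all $\sigma\in\Sigma$. Put $\psi(p)=\sup_{|w|=p}(wH\cdot H^{n-1})$. If $\psi(p)^{1/p}\to1$, then $\psi(p)=O(p^{2n-2})$.
\end{thm}

We keep these hypotheses in \S\ref{subsec_invariant} and \S\ref{subsec_relative}.

\subsection{Almost invariant classes}\label{subsec_invariant}

The point of the next lemma is that its constant does not depend on $\epsilon$.

\begin{lem}\label{lem_M}
Put $c_n=2n^{n+1}$. For each $\epsilon>0$ there is a class $M_\epsilon\in\cN$ such that $wM_\epsilon\leqslant c_ne^{\epsilon|w|}M_\epsilon$ for every word $w$.
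\end{lem}

\begin{proof}
Set $L_w=e^{-\epsilon|w|}wH$. The sequence $e^{-\epsilon p}\psi(p)$ is bounded, so by \eqref{eq_siu} all the $L_w$ are bounded by one multiple of $H$. Hence the supremum $V$ of the numbers $(L_{w_1}\cdots L_{w_n})$ is finite. Choose $w_1,\dots,w_n$ with $(L_{w_1}\cdots L_{w_n})\geqslant V/2$, and put $M_\epsilon=L_{w_1}+\dots+L_{w_n}$.

Then $(M_\epsilon^n)\geqslant V/2$, and $(L_w\cdot M_\epsilon^{n-1})\leqslant n^{n-1}V$ for every word $w$. Inequality \eqref{eq_siu} gives $L_w\leqslant2n^nM_\epsilon$. Therefore
\[
e^{-\epsilon|w|}wM_\epsilon=L_{ww_1}+\dots+L_{ww_n}\leqslant2n^{n+1}M_\epsilon.\qedhere
\]
\end{proof}

From now on we write $M=M_\epsilon$ and $v_j=(H^{n-j}\cdot M^j)$. By the Khovanskii--Teissier inequalities, we can fix a sequence of values of $\epsilon$ tending to $0$ along which the limits
\[
\eta_j=\lim\frac{v_{j-1}v_{j+1}}{v_j^2}\in[0,1]\qquad(1\leqslant j\leqslant n-1)
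\]
exist. All limits in $\epsilon$ are taken along this sequence, with the words involved kept fixed.

\subsection{Relative degrees}\label{subsec_relative}

We measure degrees along the cycles $M^j$, as one does along the fibres of an invariant fibration.

\begin{defi}
For $0\leqslant j\leqslant n-1$ and $A,B\in\cN$, put
\[
d_j(A,B)=\limsup_{\epsilon\to0}\frac{(B\cdot A^{n-j-1}\cdot M^j)}{(A^{n-j}\cdot M^j)},\qquad
\psi_j(p)=\sup_{|w|\leqslant p}d_j(H,wH).
\]
\end{defi}

One has $1\leqslant\psi_j(p)\leqslant\kappa^p$ and $\psi(p)\leqslant(H^n)\psi_0(p)$.

\begin{lem}\label{lem_invariance}
Let $1\leqslant j\leqslant n-1$ and suppose that $\eta_j=0$. Then $d_j(uA,uB)=d_j(A,B)$ for every word $u$ and all $A,B\in\cN$.
\end{lem}

\begin{proof}
Write $A'=uA$, $B'=uB$ and $M'=uM$. For $0\leqslant l\leqslant j$, put
\[
x_l=\frac{(B'\cdot A'^{\,n-j-1}\cdot M^l\cdot M'^{\,j-l})}{(A'^{\,n-j}\cdot M^l\cdot M'^{\,j-l})}.
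\]
Then $\limsup x_j=d_j(uA,uB)$. Since $u$ is a similitude, $\limsup x_0=d_j(A,B)$. It suffices to show that $\sqrt{x_{l+1}}-\sqrt{x_l}\to0$ for $0\leqslant l<j$. Lemma \ref{lem_ptolemy} with $\Omega=A'^{\,n-j-1}M^lM'^{\,j-1-l}$ gives
\[
|\sqrt{x_{l+1}}-\sqrt{x_l}|^2\leqslant\frac{[A',B']\,[M,M']}{[A',M]\,[A',M']}.
\]

We bound the right-hand side with constants independent of $\epsilon$. The fixed classes $A'$, $B'$, $uH$ and $H$ are bounded by multiples of one another, and $M'\leqslant2c_nM$ for small $\epsilon$ by Lemma \ref{lem_M}. Hence $[A',B']=O(v_{j-1})$ and $[M,M']=O(v_{j+1})$. For the same reasons, $[A',M]$ and $[A',M']$ are bounded below by a positive multiple of $((uH)^{n-j}\cdot M'^{\,j})$, which is itself a fixed positive multiple of $v_j$. The right-hand side is thus $O(v_{j-1}v_{j+1}/v_j^2)$, and it tends to $0$.
\end{proof}

\begin{prop}\label{prop_steps}
For all $p\geqslant1$ and $1\leqslant j\leqslant n-1$, the following properties hold.
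\begin{enumerate}
\item[(i)] One has $\psi_{n-1}(p)\leqslant nc_n$.
\item[(ii)] If $\eta_j>0$, then $\psi_{j-1}(p)\leqslant2\eta_j^{-1}\psi_j(p)$.
\item[(iii)] If $\eta_j=0$, then $\psi_{j-1}(p)\leqslant Cp^2\psi_j(p)$, where $C$ depends only on $n$ and $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a word $w=\sigma_1\cdots\sigma_l$ with $l\leqslant p$, and put $B=wH$.

(i) By \eqref{eq_siu}, we have $H\leqslant n(v_{n-1}/v_n)M$. Applying $w$ and Lemma \ref{lem_M} gives $B\leqslant nc_ne^{\epsilon l}(v_{n-1}/v_n)M$. Intersect with $M^{n-1}$, divide by $v_{n-1}$, and let $\epsilon\to0$.

(ii) Theorem \ref{thm_JL}, with center $M$ and $\Omega=H^{n-j-1}M^{j-1}$, gives
\[
v_{j+1}\,(B\cdot H^{n-j}\cdot M^{j-1})\leqslant2\,v_j\,(B\cdot H^{n-j-1}\cdot M^j).
\]
Dividing by $v_{j-1}v_{j+1}$ and letting $\epsilon\to0$, we obtain $d_{j-1}(H,B)\leqslant2\eta_j^{-1}d_j(H,B)$.

(iii) Put $m=n-j$, $u_k=\sigma_1\cdots\sigma_k$ and $H_k=u_kH$. Then $H_0=H$, $H_l=B$ and
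\begin{equation}\label{eq_neighbours}
\kappa^{-1}H_k\leqslant H_{k+1}\leqslant\kappa H_k .
\end{equation}
Apply Proposition \ref{prop_weyl} to the classes $(H_k,M,u_kM)$ with $(a,b,r)=(j-1,0,1)$. Its constant is $j(n-j+1)\leqslant n^2$, and $\rho_1(M,u_kM)\leqslant c_ne^{\epsilon k}$ by Lemma \ref{lem_M}. Hence
\begin{equation}\label{eq_weyl_use}
\rho_j(H,M)=\rho_j(H_k,u_kM)\leqslant n^2c_ne^{\epsilon k}\rho_j(H_k,M).
\end{equation}

For a product $\Xi$ of $m$ classes of $\cN$, define
\[
\theta(\Xi)=\sqrt{\frac{(B\cdot\Xi\cdot M^{j-1})}{(\Xi\cdot M^j)}} .
\]
We pass from $\Xi=H_k^m$ to $\Xi=H_{k+1}^m$ by changing one factor at a time. Let $\Xi_0$ be a monomial of degree $m-1$ in $H_k$ and $H_{k+1}$. Lemma \ref{lem_ptolemy} with $\Omega=\Xi_0M^{j-1}$ gives
\[
|\theta(H_k\Xi_0)-\theta(H_{k+1}\Xi_0)|^2\leqslant\frac{[M,B]\,[H_k,H_{k+1}]}{[M,H_k]\,[M,H_{k+1}]}.
\]
Each of the four intersection numbers on the right contains at most $m$ factors $H_{k+1}$. Replacing them by $H_k$ and using \eqref{eq_neighbours}, we bound the right-hand side by
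\[
\kappa^{4m}\frac{y_k}{\rho_j(H_k,M)},\qquad\text{where}\quad y_k=\frac{(B\cdot H_k^{m-1}\cdot M^j)}{(H_k^m\cdot M^j)} .
\]
We add up these $ml$ steps. Since $\theta(H_l^m)^2=\rho_j(H_l,M)^{-1}$, we get
\[
\theta(H^m)\leqslant\frac1{\sqrt{\rho_j(H_l,M)}}+m\kappa^{2m}\sum_{k=0}^{l-1}\sqrt{\frac{y_k}{\rho_j(H_k,M)}} .
\]

Now $\rho_j(H,M)\,\theta(H^m)^2=(B\cdot H^m\cdot M^{j-1})/v_{j-1}$, and the upper limit of this quantity is $d_{j-1}(H,B)$. We multiply the last inequality by $\sqrt{\rho_j(H,M)}$, use \eqref{eq_weyl_use}, and let $\epsilon\to0$:
\[
\sqrt{d_{j-1}(H,B)}\leqslant n\sqrt{c_n}\,\Bigl(1+m\kappa^{2m}\sum_{k=0}^{l-1}\sqrt{d_j(H_k,B)}\Bigr).
\]
By Lemma \ref{lem_invariance}, $d_j(H_k,B)=d_j(H,\sigma_{k+1}\cdots\sigma_lH)\leqslant\psi_j(p)$. Since $l\leqslant p$ and $\psi_j(p)\geqslant1$, assertion (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_similitudes}]
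Start from Proposition \ref{prop_steps}.(i), and apply (ii) or (iii) for $j=n-1,\dots,1$. Each of these $n-1$ steps costs a factor $O(p^2)$. Hence $\psi(p)\leqslant(H^n)\psi_0(p)=O(p^{2n-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_C}}

By the Khovanskii--Teissier inequalities, all the degrees are bounded on $S$. In particular $\delta(f)=\deg_n(f)/(H^n)$ is bounded on $S$, and it is at least $1$.

The case $a=b=0$ of Theorem \ref{thm_B} shows that the sequence $\binom ni\deg_i(S^p)/(H^n)$ is submultiplicative. By Fekete's lemma it is bounded below by $\lambda_i(S)^p$, and $\lambda_i(S)\geqslant1$ because degrees are positive integers. This gives the lower bound.

For the upper bound, \eqref{eq_siu} yields
\[
\tilde fH\leqslant n\frac{\deg_1(f)}{(H^n)}\,H,\qquad H\leqslant n\frac{\deg_{n-1}(f)}{\delta(f)(H^n)}\,\tilde fH .
\]
So the classes $\tilde fH$ and $\tilde f^{-1}H$, for $f\in S$, lie between two fixed positive multiples of $H$. Take
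\[
\Sigma=\{\lambda_1(S)^{-1}\tilde f: f\in S\}\quad\text{if }i=1,\qquad
\Sigma=\{\lambda_{n-1}(S)^{-1}\delta(f)\tilde f^{-1}: f\in S\}\quad\text{if }i=n-1.
\]
In both cases \eqref{eq_words} gives $\psi(p)=\deg_i(S^p)/\lambda_i(S)^p$. The hypotheses of Theorem \ref{thm_similitudes} are thus satisfied, and its conclusion is the required upper bound.\qed

\end{document}
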